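\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newenvironment{Proof}{{\bf Proof.}}{\hfill$\scriptstyle\blacksquare$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Convergence of amplitude and frequency operators]{Convergence of amplitude and frequency operators and the critical growth in the Baker--Gammel--Wills problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the convergence of the amplitude and frequency sums
$$
\sum_{k=1}^n\mu_kh(\la_kz)
$$
that interpolate a function $f$ at the origin with multiplicity $2n$. For $h(z)=1/(1-z)$ they are Pad\'e approximants, and the existence of a convergent subsequence is the Baker--Gammel--Wills problem.

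We find the critical growth in this problem for functions meromorphic in the plane: it is hyper-order two. A convergent subsequence exists whenever $\log T(r,f)=O(r^{2-\eps})$, and there is a function with $\log T(r,f)=O(r^2\log^3r)$ for which none exists. The example is built from a solution of the Toda lattice whose complex time varies from site to site. The convergence theorem also holds for interpolation of entire functions by exponential sums and by sums with other classical basis functions.
\end{abstract}

\section{Introduction and statement of the problem}

In \cite{CD} Chunaev and Danchenko interpolate a function $f(z)=\sum f_mz^m$ by the \textit{amplitude and frequency sums}
\begin{equation}\label{H}
H_n(z)=\sum_{k=1}^n\mu_kh(\la_kz),\qquad \mu_k,\la_k\in\mathbb C,
\end{equation}
where $h(z)=\sum h_mz^m$, $h_m\ne0$, is a fixed \textit{basis function}. The requirement $f-H_n=O(z^{2n})$ amounts to Prony's moment problem
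\begin{equation}\label{mom}
\sum_{k=1}^n\mu_k\la_k^m=s_m:=f_m/h_m,\qquad m=\overline{0,2n-1}.
\end{equation}
This describes the error for fixed $n$ as $z\to0$. The present paper asks whether $H_n(z)\to f(z)$ for fixed $z$ as $n$ grows. The difficulty is that the size of the moments does not control the size of the frequencies $\la_k$, so the arguments $\la_kz$ can even leave the domain of $h$; compare \cite[\S7]{CD}.

It is convenient to define $H_n$ for every $n$. Put $F(\la)=\sum s_m\la^{-m-1}$, and choose polynomials $p\not\equiv0$ and $p^*$ with $\deg p\le n$ and $pF-p^*=O(\la^{-n-1})$ as formal series. The fraction $R_n=p^*/p=\sum S_m\la^{-m-1}$ does not depend on this choice. We set
$$
H_n(z)=\sum_{m=0}^\infty h_mS_mz^m .
$$
If the system (\ref{mom}) is regular in the sense of \cite{CD}, then $R_n=\sum\mu_k/(\la-\la_k)$, and we recover (\ref{H}). In general $H_n$ solves the same problem of order $\deg R_n$, and multiple poles of $R_n$ give terms $z^jh^{(j)}(\la_kz)$.

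For $h(z)=1/(1-z)$ the function $zH_n(z)$ is the diagonal Pad\'e approximant of $zf(z)$. Baker, Gammel and Wills \cite{BGW} conjectured that, for a function meromorphic in a disc centred at the origin, a subsequence of the diagonal approximants converges locally uniformly in the disc away from the poles.

Let $T(r,f)$ be the Nevanlinna characteristic. The upper and lower limits of $\log\log T(r,f)/\log r$ as $r\to\infty$ are the \textit{hyper-order} and the \textit{lower hyper-order} of $f$. Functions of finite order have hyper-order zero, and $\exp\exp z$ has hyper-order one. Our main result is that the conjecture breaks down exactly at hyper-order two.

\begin{theorem}\label{main}
Let $h(z)=1/(1-z)$.

$(a)$ Suppose that $f$ is meromorphic in $\mathbb C$, analytic at the origin and of lower hyper-order less than $2$. Then a subsequence of $H_n$ converges to $f$ uniformly on every compact set without poles of $f$.

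$(b)$ There is a function $f$, meromorphic in $\mathbb C$ and analytic for $|z|\le1$, such that
$$
\log T(r,f)=O(r^2\log^3r)
$$
and $H_n$ has a pole in $|z|<1$ for every sufficiently large $n$.
\end{theorem}

The positive part extends to other basis functions, although the series $F$ may then diverge everywhere.

\begin{theorem}\label{other}
Let $|h_m|^{1/m}\asymp m^{-\alpha}$ for some $\alpha>0$; for example, let $h(z)$ be $e^z$, $\cos\sqrt z$ or $J_0(\sqrt z)$. If $f$ is entire and of hyper-order less than $2$, then a subsequence of $H_n$ converges to $f$ uniformly on compact subsets of $\mathbb C$.
\end{theorem}

Theorems \ref{main}$(a)$ and \ref{other} are proved in Section \ref{upper}. Theorem \ref{main}$(b)$ is proved in Sections \ref{toda} and \ref{example}, which do not use Section \ref{upper} or its notation.

\section{Convergence in classical problems}

{\bf \thesection.1. Pad\'e approximants.} For functions meromorphic in the plane, the diagonal approximants converge in capacity, by the Nuttall--Pommerenke theorem \cite{Pom}. Wallin \cite{Wal} showed that the whole sequence can be unbounded at every non-zero point, even for an entire function. Thus one has to pass to a subsequence in Theorem \ref{main}$(a)$.

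Lubinsky \cite{Lub85} proved the conjecture of \cite{BGW} for entire functions whose coefficients decrease very rapidly or irregularly. He also showed \cite{Lub95} that, for any analytic germ, along a subsequence the origin attracts only a vanishing proportion of the poles. The conjecture in a disc was disproved by Lubinsky \cite{Lub03}, and then for an algebraic function by Buslaev \cite{Bus}. Neither of these examples is meromorphic in the plane.

\medskip

{\bf \thesection.2. Exponential sums.} Kammler \cite{Kam} proved convergence of Prony's interpolants for completely monotone functions. Sidi and Lubinsky \cite{SL} allowed complex measures, but chose the exponents in advance and imposed fewer interpolation conditions. Chunaev \cite{Chu} estimated the frequencies of sums with equal amplitudes, which interpolate with multiplicity $n+1$. Theorem \ref{other} keeps all $2n$ conditions and assumes no positivity.

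\medskip

{\bf \thesection.3. Origin of the methods.} Section \ref{upper} treats transfer matrices as points of a hyperbolic space \cite{GH}. Lemma \ref{signs} is related to the avalanche principle of Goldstein and Schlag \cite{GS}. In Section \ref{toda} we start from the classical Riccati equations for Weyl functions under the Toda flow \cite{Tes}. That a complex oscillating perturbation can leave a spectrum unchanged was shown by Gasymov \cite{Gas}. Adding ever faster oscillations, each with a small quadratic gain, is an idea of Nash \cite{Nash}.

\section{Estimates of the frequencies}\label{upper}

{\bf \thesection.1. Transfer matrices.} Let $N$ be large and $F=\varphi/\psi$, where $\varphi,\psi$ are analytic for $1<|\la|\le\infty$ and
\begin{equation}\label{class}
|\varphi|\le1,\qquad |\psi|\le1,\qquad \varphi(\infty)=0,\qquad |\psi(\infty)|\ge e^{-N^{1/4}}.
\end{equation}
Fix $\eps\in(0,1/100)$ and put
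$$
r=(\log N)^{1/2+10\eps},\qquad K=\log r .
$$
In this section the constants $C,c>0$ depend only on $\eps$. The symbol $o(\cdot)$ refers to $N\to\infty$ and is uniform in all the data other than $\eps$.

Assume for now that no Hankel determinant of $F$ vanishes. Then $R_n=p_n^*/p_n$, where $p_n$ is monic of degree $n$, and $q_n:=p_nF-p_n^*=\eta_n\la^{-n-1}+\cdots$ with $\eta_n\ne0$. Put $p_{-1}=0$ and $q_{-1}=\eta_{-1}=1$. The three-term recurrence takes the form
$$
Y_n:=\begin{pmatrix}p_n&\psi q_n\\ p_{n-1}/\eta_{n-1}&\psi q_{n-1}/\eta_{n-1}\end{pmatrix},\qquad
Y_{n+1}=\begin{pmatrix}\la-b_n&-\eta_n\\1/\eta_n&0\end{pmatrix}Y_n .
$$
A \textit{frame of order} $n$ is a matrix $X=\operatorname{diag}(w,1/w)Y_n$ with $w>0$. Frames are ordered lexicographically by $(n,w)$. Let $P,Q$ be the columns of $X$, so that $\det X=\psi$, $P=O(\la^n)$ and $Q=O(\la^{-n})$. If the orders of $X$ and $X'$ differ by $k$, then
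\begin{equation}\label{transfer}
X'X^{-1}=\bigl(P'\,(Q_2,-Q_1)-Q'\,(P_2,-P_1)\bigr)/\psi
\end{equation}
is a polynomial matrix of degree $k$ and determinant one. Using Euclidean and operator norms, put
$$
u_X=\log\|Q\|,\quad v_X=\log\|P\|,\quad d_\la(X,X')=\log\|X'X^{-1}(\la)\|,\quad D=\max_{|\la|\le r}d_\la .
$$
Both $d_\la$ and $D$ are pseudometrics, and $u,v$ are $1$-Lipschitz for $d_\la$. Let $\omega$ be normalized area on the annulus $r/2\le|\la|\le r$.

\begin{lemma}\label{basic}
Consider frames whose orders differ by at most $k$, where $k\ge1$. Then
\begin{equation}\label{cartan}
\int(D-d_\la)\,d\omega\le Ck,\qquad \omega\{d_\la\le D-y\}\le Ce^{-2y/k},
\end{equation}
\begin{equation}\label{four}
\begin{split}
d_\la(X,Y)+d_\la(Z,W)\le\max\{&d_\la(X,Z)+d_\la(Y,W),\\ &d_\la(Y,Z)+d_\la(X,W)\}+\log4 .
\end{split}
\end{equation}
Inequality $(\ref{four})$ remains true if $d_\la(\cdot,W)$ is replaced by $u(\la)$ or by $v(\la)$. It also holds for $D$, with $Ck$ in place of $\log4$.
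\end{lemma}
\begin{Proof}
Rescale so that $r=1$. Choose unit vectors for which the corresponding matrix element $g$ of (\ref{transfer}) has maximum modulus $e^D$ in the unit disc. There $|g(\la)|\ge e^D3^{-k}\prod|\la-\zeta|$, the product being over the zeros with $|\zeta|\le2$. Integration gives the first estimate in (\ref{cartan}). The second follows from P\'olya's theorem: a monic polynomial of degree $j$ has modulus at most $\delta^j$ on a set of area at most $\pi\delta^2$.

Up to sign, the entries of $\psi XY^{-1}$ are the determinants formed by a row of $X$ and a row of $Y$. Pl\"ucker's identity for four rows and the triangle inequality give (\ref{four}) for Hilbert--Schmidt norms, with constant $\log2$. Passing to operator norms costs another $\log 2$. For $u$ or $v$, replace $W$ by the single row $(1,0)$ or $(0,1)$. For $D$, integrate and use (\ref{cartan}).
\end{Proof}

\begin{lemma}\label{geod}
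Let the orders of $X\le X'$ differ by $k\ge0$. If $s,t\ge0$ and $s+t\ge D(X,X')$, then some frame $Z$ with $X\le Z\le X'$ satisfies
$$
D(X,Z)\le s+Ck,\qquad D(Z,X')\le t+Ck .
$$
\end{lemma}
\begin{Proof}
We may assume that $s+t=D(X,X')$. For $k=0$ we have $D=\log(w'/w)$, and the claim is clear. We continue by induction.

Let $m$ be the integer part of the mean of the two orders. Take frames $W$ of order $m$ with large parameter $w$, and $W'$ of order $m+1$ with parameter $1/(|\eta_m|w)$. Then $X\le W<W'\le X'$ and $D(W,W')\le1$, since $W'W^{-1}$ tends to a unitary matrix as $w\to\infty$.

Put $a=D(X,W)$ and $b=D(W,X')$. Interchanging $(X,W,s)$ and $(X',W',t)$ if necessary, we have $s-t\le a-b+2$, and hence $s\le a+1$. By induction there is $Z$ between $X$ and $W$ with $D(X,Z)\le s+Ck/2$ and $D(Z,W)\le a+1-s+Ck/2$. Lemma \ref{basic} gives, with an absolute constant $C'$,
$$
D(Z,X')+a\le\max\{s+b,\ a+1+t\}+Ck/2+C'k\le a+t+2+Ck/2+C'k .
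$$
This closes the induction if $C\ge2C'+4$.
\end{Proof}

{\bf \thesection.2. Levels.} Put $U_X=\int u_X\,d\omega$ and $B_X=\log w+nK$. For fixed order, $U$ is continuous in $w$ and tends to $+\infty$ as $w\to0,\infty$. For $\ell\ge N$ let $X_\ell$ be the first frame with $U\le-\ell$, and let $n(\ell)$ be its order. Its existence is part of the next lemma. Clearly $U_{X_\ell}=-\ell$ and $X_\ell>Y_0$.

\begin{lemma}\label{top}
We have $n(\ell)\le3\ell/K+1$ and $B_{X_\ell}=\ell+o(\ell)$. For $|\la|\ge r/2$,
\begin{equation}\label{uv}
u_{X_\ell}\le-\ell-n(\ell)\log\frac{|\la|}r+o(\ell),\qquad v_{X_\ell}\le\ell+n(\ell)\log\frac{|\la|}r+o(\ell).
\end{equation}
Moreover, there is $L\in[10N/\eps,CN]$ with $Kn(L)\le L/(1-\eps)$.
\end{lemma}
\begin{Proof}
Let $Z\ge Y_0$ have order $n$. Put $D=D(Y_0,Z)$ and $M=\max_{|\la|\ge r/2}u_Z$. By the maximum principle, $u_Z\le D+1-n\log|\la|$ for $|\la|>1$. Also $M\ge U_Z\ge-N^{1/4}-D$. Apply Lemma \ref{geod} to $Y_0,Z$ with the positive parts of $s=(D-M)/2$ and $t=(D+M)/2$. For the resulting frame $Z'\le Z$, inequality (\ref{four}) gives $u_{Z'}+d_\la(Y_0,Z)\le t+C(n+N^{1/4})$ on the annulus. Therefore
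\begin{equation}\label{half}
U_{Z'}\le-(D-M)/2+C(n+N^{1/4}).
\end{equation}
For $n=\lceil3\ell/K\rceil$ this is less than $-\ell$, which proves the first assertion.

For $Z=X_\ell$ we have $U_{Z'}\ge-\ell$, so $D-M\le2\ell+o(\ell)$. The function $D+1-u_Z$ is non-negative and superharmonic for $1<|\la|\le\infty$. Its circular means are concave and non-decreasing in $\log|\la|$. Hence its mean over $|\la|=r/K$ is at least $(1-o(1))(D+1+\ell)$, and Poisson's inequality gives the same lower bound pointwise for $|\la|\ge r/2$. Comparing the two bounds for $D-M$, we get $D\le\ell+o(\ell)$ and $M\le-\ell+o(\ell)$. The maximum principle now yields (\ref{uv}). Letting $\la\to\infty$ in (\ref{uv}) gives the formula for $B$.

The argument remains valid with $r^\eps$ in place of $r$. Apply it there with $\ell_0=10N/\eps$, obtaining a frame of order $n_0\le CN/K$. The circular means of $u+n_0\log|\la|$ do not increase. So at the radius $r$ this frame has $U\le-L$, where $L=\ell_0+(1-\eps)Kn_0$.
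\end{Proof}

Since $u+v\ge\log|\psi|$, it follows that for $N\le\ell\le L$
\begin{equation}\label{topsign}
u_{X_\ell}=-\ell+o(L),\qquad v_{X_\ell}=\ell+o(L)
\end{equation}
at the points where
\begin{equation}\label{points}
r/2\le|\la|\le r^{1+o(1)},\qquad |\psi(\la)|\ge e^{-\sqrt N}.
\end{equation}
By (\ref{transfer}), (\ref{uv}) and (\ref{cartan}), we also have
\begin{equation}\label{topD}
D(X_\ell,X_{\ell'})\le|\ell-\ell'|+o(L),\qquad \ell,\ell'\in[N,L].
\end{equation}
We will show that such estimates persist on short intervals around suitable levels.

A \textit{scale} is a number $x=2^{-j}\eps L/100\ge\sqrt K$, $j\ge0$. There are $O(\log N)$ scales. The \textit{grid} of the scale $x$ consists of the multiples of $y=x/\lceil10^3\eps^{-2}\rceil$ in $[-8x,8x]$. Once a level $\ell$ is fixed, we abbreviate the frame $X_{\ell+a}$ to $a$, and write $n_a$, $u_a$, $D(a,b)$ and so on.

\begin{lemma}\label{select}
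There is a set $S\subset[\eps L/2,(1-\eps/2)L]$ of measure at least $\eps L/2$ with the following property. If $\ell\in S$, then $K(n_{8x}-n_{-8x})\le Cx$ for every scale. For all but at most $C$ scales, $K(n_b-n_a)\le(1+5\eps)(b-a)$ for all grid points $a<b$.
\end{lemma}
\begin{Proof}
Let $S_0$ be the set of $\ell\in[N,L]$ such that $K(n(\ell')-n(\ell))\le(1+4\eps)(\ell'-\ell)$ for all $\ell'\in[\ell,L]$. By the rising sun lemma its complement has measure at most $Kn(L)/(1+4\eps)\le(1-2\eps)L$. Thus $S_0$ has measure at least $\eps L$ in the indicated interval.

Call $x$ exceptional for $\ell\in S_0$ if $[\ell-9x,\ell+9x]$ contains an interval of length $\eps y/2$ missing $S_0$. A gap $I$ of $\overline{S_0}$ can cause this only when $x\le C|I|$, and only for a set of $\ell$ of measure at most $18x$. Summing over $x$ and $I$, the number of exceptional scales has integral at most $CL$. So it is bounded on a subset $S$ of the required measure.

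For a non-exceptional scale, choose a point of $S_0$ in $[\ell+a-\eps y/2,\ell+a]$. This gives the second assertion. The first follows because every scale is at most a bounded factor below a non-exceptional scale or the largest scale.
\end{Proof}

{\bf \thesection.3. Passage through the scales.} Fix $\ell\in S$. We call the scale $x$ \textit{straight at} $\la$ if $d_\la(a,b)\le b-a+y$ for all $-8x\le a<b\le8x$, and $d_\la(a,b)\ge\eps(b-a)$ for all grid points $a<b$.

\begin{lemma}\label{signs}
Suppose that $\la$ satisfies $(\ref{points})$ and that all scales $\ge x$ are straight at $\la$. Then for $-4x\le a<b\le4x$
\begin{equation}\label{bus}
u_a-u_b=d_\la(a,8x)-d_\la(b,8x)+O(1).
\end{equation}
If also $b-a\ge x$, then $u_a-u_b\ge\eps x/2$ and $v_b-v_a\ge\eps x/2$.
\end{lemma}
\begin{Proof}
By Gromov's theorem \cite[Ch.~2]{GH}, a finite pseudometric space satisfying (\ref{four}) maps into a tree with an additive error depending only on its cardinality. Apply this to the grid. The error is $O(1)$, while $y\to\infty$.

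For grid points $a<b<c$, the median of their images lies on a segment joining two consecutive grid points of $[a,b]$, and also on such a segment for $[b,c]$. These segments have length at most $3y$. By straightness their outer endpoints are at most $7/\eps$ grid steps apart, so the median is within $21y/\eps$ of the image of $b$. Rounding to the grid, we obtain
\begin{equation}\label{morse}
d_\la(a,c)\ge d_\la(a,b)+d_\la(b,c)-\eps x/4,\qquad -8x\le a\le b\le c\le8x .
\end{equation}

Suppose that $u_{4x}\ge u_{8x}$. For $|a|\le4x$ consider the sums
$$
d_\la(a,8x)+u_{4x},\qquad d_\la(a,4x)+u_{8x},\qquad d_\la(4x,8x)+u_a .
$$
By (\ref{morse}) the first exceeds the second by at least $3\eps x$. By (\ref{four}) the first and third then differ by at most $\log4$. This proves (\ref{bus}), and (\ref{morse}) gives $u_a-u_b\ge\eps x/2$ when $b-a\ge x$.

In particular $u_{2x}\ge u_{4x}$, which is our supposition for the next scale. For the largest scale it holds by (\ref{topsign}). The argument for $v$ is symmetric.
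\end{Proof}

\begin{lemma}\label{quasi}
For $\ell\in S$, every scale $x$ and $-8x\le a<b\le8x$,
\begin{equation}\label{D}
b-a\le D(a,b)\le b-a+o(x).
\end{equation}
\end{lemma}
\begin{Proof}
The lower bound holds because $U_a-U_b=b-a$. For the largest scale the upper bound is (\ref{topD}). Assume it for all scales $\ge x$, with the grid step in place of the $o$-term. We prove it for $x/2$, with an $o$-term that is uniform over the scales.

By (\ref{cartan}) and Lemma \ref{select}, the hypotheses of Lemma \ref{signs} fail on a set of $\omega$-measure at most
$$
Cr^{-2(1-\eps)/(1+5\eps)}\log N+Cr^{-c}+N^{-1/4}=o(1).
$$
Let $-4x\le a<b\le4x$. We have $|u_a-u_b|\le Cx$ on the annulus, and the orders involved differ by $o(x)$. So (\ref{bus}) and (\ref{cartan}) show that $u_a-u_b$ is within $o(x)$ of a constant in $L^1(\omega)$. This constant can be taken to be $b-a$.

Apply Lemma \ref{geod} with $s+t=D(a,b)$ and $s-t=b-a$. The frame $Z$ obtained satisfies
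$$
u_Z+d_\la(a,b)\le\max\{u_a+t,\ u_b+s\}+o(x).
$$
Integration gives $U_Z\le U_b-t+o(x)$. But $Z\le X_{\ell+b}$, so $U_Z\ge U_b$. Hence $t=o(x)$.
\end{Proof}

\begin{lemma}\label{outer}
There are $R=r^{1+o(1)}\ge2r$ and a set $S'\subset S$ of measure at least $\eps L/3$ with the following property. For each $\ell\in S'$ and all $t\in[R,2R]$ outside a set of length $o(1)$, every scale is straight at every point of the circle $|\la|=t$.
\end{lemma}
\begin{Proof}
For $a<b$, the upper left entry of the matrix (\ref{transfer}) has the form
$$
e^{B_b-B_a}\prod_{i=1}^{n_b-n_a}\frac{\la-\zeta_i}r .
$$
Put $E(\ell)=\ell-B_{X_\ell}$. Jensen's formula and (\ref{D}) give, with some $\delta=o(1)$,
\begin{equation}\label{jensen}
0\le\sum\log^+(|\zeta_i|/r)\le E(\ell+b)-E(\ell+a)+\delta x .
\end{equation}
By Lemma \ref{top} we may also assume that $|E|\le\delta L$ and $\delta\ge1/K$.

Remove from $S$ the levels for which $E(\ell+b)-E(\ell+a)>\sqrt\delta\,x$ for some scale $x$ and some $-8x\le a<b\le8x$. By Vitali's lemma, finitely many disjoint intervals $[\ell_i-8x_i,\ell_i+8x_i]$ of this kind have fivefold dilations covering all removed levels. Between $\ell_i+b_i$ and $\ell_{i+1}+a_{i+1}$ the function $E$ decreases by at most $C\delta(\ell_{i+1}-\ell_i)$. This follows from (\ref{jensen}), or from $|E|\le\delta L$ if the distance exceeds the largest scale. Adding the increments, we get $\sqrt\delta\sum x_i\le C\delta L$. So the removed set has measure $o(L)$.

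Put $R=2r^{1+\delta^{1/4}}$. For a remaining level, (\ref{jensen}) shows that the number $\nu$ of zeros with $|\zeta_i|\ge R/2$ is $o(x/K)$. By P\'olya's theorem on the real line, the product of $|t-|\zeta_i||$ over these zeros is at least $r^{-2\nu}$ outside a set of length $4r^{-2}$. For the other zeros $|\la-\zeta_i|\ge r$ when $|\la|=t\ge R$. Thus on the circle
$$
d_\la(a,b)\ge B_b-B_a-3\nu K\ge b-a-o(x).
$$
All pairs of all grids together exclude a length $O(r^{-2}\log N)=o(1)$. Finally, $d_\la(a,b)\le D(a,b)+(n_b-n_a)\log(2R/r)\le b-a+o(x)$ for all pairs.
\end{Proof}

{\bf \thesection.4. Main theorem about the frequencies.}

\begin{theorem}\label{freq}
Let $\gamma>1/2$ and $N\ge N_0(\gamma)$, and let $F=\varphi/\psi$ satisfy $(\ref{class})$. Then there is $n\le N$ such that
$$
|F(\la)-R_n(\la)|\le e^{-N}\qquad\text{if}\quad|\la|>(\log N)^\gamma,\quad|\psi(\la)|>e^{-\sqrt N}.
$$
In particular, if $\psi=1$, then all the frequencies of $R_n$ satisfy $|\la_k|\le(\log N)^\gamma$.
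\end{theorem}
\begin{Proof}
Take $10\eps<\gamma-1/2$. Choose $cN^{0.3}$ levels in $S'$ at mutual distances at least $N^{0.7}$. The function $\psi$ has at most $CN^{1/4}$ zeros in $|\la|\ge2$. By the Poisson--Jensen formula, (\ref{points}) holds on $|\la|=t\in[R,2R]$ unless $t$ is within $1/N$ of the modulus of a zero. Averaging over $t$, we find such a circle on which Lemma \ref{outer} applies to at least half of the chosen levels. Let $P^i,Q^i$ be the columns of their frames, in increasing order.

Apply Lemma \ref{signs} at the smallest scale $x$ with $a=0$, $b=x$. Then (\ref{transfer}) gives, on the circle,
$$
\|P^i\|\|Q^i\|/|\psi|\le e^{d_\la(0,x)}\le e^{C\sqrt K}.
$$
Lemma \ref{signs} at a scale comparable with the distance between two levels, or (\ref{topsign}) for distant levels, now gives
\begin{equation}\label{off}
\|P^i\|\|Q^j\|/|\psi|\le e^{-cN^{0.7}},\qquad i<j .
\end{equation}

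Use the variable $z=t/\la$ and put $g_i=P^i_1Q^i_2/\psi$. We claim that on the unit circle some $g_i$ is within $e^{-N^{2/3}}$ of $H^\infty$. Otherwise, by Nehari's duality, there are polynomials $\alpha_i,\beta_i$ of unit $H^2$ norm with $|\frac1{2\pi}\oint g_i\alpha_i\beta_i\,dz|>e^{-N^{2/3}}$. Let $M_{ij}$ be the sum of the residues of $\alpha_iP^i_1\,\beta_jQ^j_2/\psi$ at the zeros of $\psi$ in $|z|<1$. The matrix $(M_{ij})$ has rank at most $CN^{1/4}$.

For $i\le j$ there is no pole at $z=0$, so $M_{ij}$ is an integral over the circle. For $i>j$ the same is true after replacing $P_1^iQ_2^j$ by $P_2^jQ_1^i$. This does not change the residues, since the difference is $\psi$ times a polynomial in $\la$. By (\ref{off}) the matrix is strictly diagonally dominant. Its rank is then at least $cN^{0.3}$, a contradiction.

Thus for one of our frames $g=P_1Q_2/\psi$ satisfies $|g-g_0|\le e^{-N^{2/3}}$ on the circle, with $g_0\in H^\infty$ and $|g_0|\le e^{C\sqrt K}$. By the maximum principle $|\psi(g-g_0)|\le e^{-N^{2/3}}$ for $|z|<1$. Since $g=1$ at $z=0$, Schwarz's lemma gives $|g|\ge1/2$ when $|\la|\ge te^{C\sqrt K}=r^{1+o(1)}$ and $|\psi|>e^{-\sqrt N}$. It remains to use (\ref{uv}) and the identity
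$$
F-R_n=Q_1Q_2/(\psi^2g).
$$
Here the level is at least $5N$, and $n\le CL/K\le N$.

If some Hankel determinants vanish, replace $F$ by $(1-\delta)F+\delta F_0$, where $F_0(\la)=\int_0^{1/2}(\la-s)^{-1}ds$. This preserves (\ref{class}), and no determinant vanishes except for countably many $\delta\in(0,1)$. Let $\delta\to0$ along a sequence on which $n$ is constant and the normalized denominators converge. The limit satisfies the linear conditions defining $R_n$, and the estimate passes to the limit.
\end{Proof}

{\bf \thesection.5. Proofs of the convergence theorems.}

{\bf Proof of Theorem \ref{main}$(a)$.} Put $T=T(R,zf)$ and $N=\lceil(T+R)^4\rceil$. For some $\gamma>1/2$ we have $(\log N)^\gamma=o(R)$ along a sequence $R\to\infty$. By Nevanlinna's factorization, $zf=\varphi/\psi$ in $|z|<R$, where $|\varphi|,|\psi|\le1$, $|\psi(0)|=e^{-T}$, and $\psi$ vanishes only at the poles of $f$. On a fixed compact set without poles, Harnack's inequality gives $\log(1/|\psi|)=O(T)$. Theorem \ref{freq} with $\la=R/z$ yields $|zf-zH_n|\le e^{-N}$ there. The factor $z$ is removed near the origin by the maximum principle. If the indices $n$ do not tend to infinity, then $f=H_n$ for all large $n$. \hfill$\scriptstyle\blacksquare$

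\medskip

{\bf Proof of Theorem \ref{other}.} Here constants may depend on $h$. Choose $\gamma'>\gamma>1/2$ so that, for large $N$, $|f|\le e^{N/2}$ in the disc of radius $R=(\log N)^{\gamma'}$. Then
$$
|s_m|\le Ce^{N/2}\sigma^m2^{-m-1},\qquad m<2N,\qquad \sigma=CN^\alpha/R .
$$
Apply Theorem \ref{freq} with $\psi=1$ to the moments $s_m/(Ce^{N/2}\sigma^m)$, $m<2N$, continued by zeros. Truncation does not affect the approximants with $n\le N$. With $\rho=2(\log N)^\gamma$, Cauchy's inequality gives
$$
\Bigl|H_n(z)-\sum_{m<2N}f_mz^m\Bigr|\le C\rho e^{-N/2}\sum_m|h_m|(\sigma\rho|z|)^m
\le C\rho\exp\bigl(-N/2+C(\sigma\rho|z|)^{1/\alpha}\bigr).
$$
Since $(\sigma\rho)^{1/\alpha}=o(N)$, we conclude as before. \hfill$\scriptstyle\blacksquare$

\section{The Toda flow with variable time}\label{toda}

{\bf \thesection.1. Statement of the problem.} We seek a continued fraction
\begin{equation}\label{CF}
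F(\la)=\cfrac1{\la-b_1-\cfrac{a_1^2}{\la-b_2-\cdots}}
\end{equation}
with two properties. First, its coefficients vary slowly and $|a_n|+|b_n|$ stays away from zero. This will force large frequencies. Second, the Toda flow carries the coefficients to arbitrarily small ones. This will make $F$ meromorphic for $\la\ne0$.

In the direction of time $i/a$ the Toda equations are elliptic, so they have solutions whose oscillations die out. But $\arg a_n$ will be unbounded, and so each site $n$ must have its own time. This section supplies the tools for that. Its constants $C,c$ are absolute. We write $\nabla w_n=w_{n+1}-w_n$ and $\nabla^-w_n=w_n-w_{n-1}$.

\medskip

{\bf \thesection.2. States and chains.} A \textit{state} is a triple $\Pi=(b,m,l)$, where $b\in\mathbb C$ and $m,l$ belong to the Banach space of series $m=\sum_{\nu\ge1}m^{(\nu)}\la^{-\nu}$ with norm $\sum|m^{(\nu)}|100^{-\nu}$. The equations
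\begin{equation}\label{ric}
\dot b=m^{(1)}-l^{(1)},\qquad \dot m=(\la-b-m)m-m^{(1)},\qquad \dot l=l^{(1)}-(\la-b-l)l
\end{equation}
define a polynomial vector field $V$ on states. Let $\Phi^t$ be its local flow, for complex $t$. We say that $\Pi'$ \textit{follows} $\Pi$ if
$$
D_1:=m(\la-b'-m')-m^{(1)}=0,\qquad D_2:=l'(\la-b-l)-m^{(1)}=0 .
$$
The flow preserves this relation. Indeed, differentiation gives the bounded linear system
\begin{align*}
\dot D_1&=(\la-b-m-m')D_1-D_1^{(1)}+mD_2(\infty),\\
\dot D_2&=(b'-\la+l+l')D_2+(\la-b-l)D_2(\infty)-D_1^{(1)} .
\end{align*}

\begin{lemma}\label{chain}
There is $\tau_0>0$ with the following property. Let $b,A,\tau$ be sequences on $\mathbb Z$ with $\sup|b|<5$, $\sup|A|<25$ and $\sup|\tau|<\tau_0$. Then there is a unique chain of states $\Pi_n=(b_n,m_n,l_n)$ such that $\|m_n\|,\|l_n\|\le1$, $m_n^{(1)}=A_n$, and $\Phi^{-\tau_n}\Pi_{n+1}$ follows $\Pi_n$. Changing $(b,A)$ by at most $\delta$ on $|n|\ge j$ changes $\Pi_0$ by at most $C2^{-j}\delta$.

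At $\Pi_n$ the field $V$ has the components
\begin{equation}\label{field}
\dot A_n=A_n(\nabla b_n+\tau_nZ_n'),\qquad \dot b_n=\nabla^-A_n+\tau_{n-1}Z_n .
\end{equation}
Each of $Z_n,Z_n'$ has the form $\sum_{j\in\mathbb Z}K^j\cdot\nabla(b,A)_{n+j}$, where $K^j$ is a holomorphic function of the data shifted by $n$, and $|K^j|\le C2^{-|j|}$.
\end{lemma}
\begin{Proof}
Write $\Phi^{-\tau_n}\Pi_{n+1}=(\hat b,\hat m,\hat l)_{n+1}$. The conditions on the chain are
$$
m_n=\frac{A_n}{\la-\hat b_{n+1}-\hat m_{n+1}},\qquad l_{n+1}=\frac{A_n}{\la-b_n-l_n}+(l_{n+1}-\hat l_{n+1}).
$$
For small $\tau_0$ the right sides map the unit ball into the ball of radius $1/2$, with Lipschitz constant at most $1/2$, and they couple only neighbouring sites. This gives existence, uniqueness, holomorphic dependence and the locality estimate.

By (\ref{ric}), $\dot A_n=A_n(\hat b_{n+1}-b_n)$ and $\dot b_n=A_n-l_n^{(1)}$, while $\hat l_n^{(1)}=A_{n-1}$. Hence (\ref{field}) holds with bounded holomorphic $Z,Z'$ that satisfy the same locality estimate. If $b$ and $A$ are constant, the chain is the constant state with $m=l=A/(\la-b-m)$. The flow fixes this state, so $Z=Z'=0$.

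In general, pass from the constant sequence $(b_n,A_n)$ to $(b,A)$ by introducing the differences $\nabla(b,A)_{n+j}$ one at a time, in order of increasing $|j|$. Integrating the derivative of $Z_n$ or $Z'_n$ along each of these segments gives $K^j$.
\end{Proof}

Now let $t_n(s)$, $s\ge0$, be smooth complex functions with $t_n(0)=0$. Put $\theta=\partial_st$ and $\tau=\nabla t$, and write $A=a^2$, $a=e^y$. Consider the system
\begin{equation}\label{sys}
2\partial_sy_n=\theta_n(\nabla b_n+\tau_nZ'_n),\qquad \partial_sb_n=\theta_n(\nabla^-A_n+\tau_{n-1}Z_n).
\end{equation}
If $\theta$ is bounded, the chains of a solution satisfy
\begin{equation}\label{lift}
\partial_s\Pi_n=\theta_nV(\Pi_n).
\end{equation}
To see this, solve (\ref{lift}) for a short time starting from the chain at any $s$. Since the flow preserves following, the result is a chain for $\tau(s)$. Its data solve (\ref{sys}), so they agree with the given solution by uniqueness.

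\medskip

{\bf \thesection.3. Correction of approximate solutions.} For $x\ge1$ we use the algebra norm
$$
\|w\|_x=\sup|w_n|+x^{1/2}\sup_{n\ne m}|w_n-w_m|\,|n-m|^{-1/2}.
$$
We call $(t,y,b)$ \textit{$(k,\eps)$-admissible} if $\inf|a|>0$, $|a|,|b|\le3+\eps$, and for all $s\ge0$, with $x=k+s$,
\begin{equation}\label{adm}
\|\theta a-i\|_x+\|\tau/a\|_x+x\bigl(\|\nabla y\|_x+\|\partial_sy\|_x+\|\nabla b/a\|_x+\|\partial_sb/a\|_x\bigr)\le\eps .
\end{equation}
Its \textit{residual} $\rho$ consists of the differences between the two sides of the equations (\ref{sys}), divided by $2$ and by $-2ia$, respectively.

\begin{lemma}\label{corr}
There is $\eps_0>0$ with the following property. Let $(t,y,b)$ be $(k,\eps)$-admissible, where $k\ge1$ and $\eps\le\eps_0$, and let $\varrho:=\sup_s(x^2/k)\|\rho\|_x\le\eps_0$. Then $(\ref{sys})$ has a $(k,\eps+C\varrho)$-admissible solution $(t,y+p,b-2iaq)$ with $|p|+|q|\le C\varrho$.
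\end{lemma}
\begin{Proof}
For $w=(p,q)$ put $\mathcal Aw=(\nabla q,-\nabla^-p)$ and
$$
\|w\|_*=\sup_s\frac xk\bigl(\|w\|_\infty+x\|\nabla w\|_x+x\|\partial_sw\|_x\bigr).
$$
We first solve $\partial_sw-\mathcal Aw=f$, where $\|f\|_x\le k/x^2$, with $\|w\|_*\le C$.

The symbol of $\mathcal A$ at the frequency $\xi\in[-\pi,\pi]$ is Hermitian, with eigenvalues $\pm2|\sin(\xi/2)|$. Let $E_\pm$ be its spectral projections. Let $\chi_x$ be the multiplier $\chi(x\xi)$, where $\chi$ is smooth, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\begin{align*}
w(x)={}&\int_k^xe^{(x-x')\mathcal A}E_-(1-\chi_{x'})f(x')\,dx'\\
&-\int_x^\infty e^{(x-x')\mathcal A}\bigl(E_+(1-\chi_{x'})+\chi_{x'}\bigr)f(x')\,dx' .
\end{align*}
For $x'\ge x$ the symbol of $e^{(x-x')\mathcal A}\chi_{x'}$ is smooth on the scale $1/x'$. So this operator is bounded on $\ell^\infty$, and each difference $\nabla$ gains a factor $C/x'$. Its contribution obeys the required bounds.

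Split the other terms by a smooth dyadic partition $|\xi|\asymp\mu$. Only $x'\ge c/\mu$ contributes to such a piece. The piece of $f(x')$ is at most $C(\mu x')^{-1/2}k/x'^2$, and the propagator has norm at most $Ce^{-c\mu|x-x'|}$. Hence the piece of $w(x)$ is at most
$$
Ck\mu\min\{1,(\mu x)^{-5/2}\}.
$$
Summing over $\mu$ gives $\|w\|_\infty\le Ck/x$ and $\|\nabla w\|_x\le Ck/x^2$. The equation then bounds $\partial_sw$.

Now substitute $(y+p,b-2iaq)$ in (\ref{sys}). We get $\partial_sw-\mathcal Aw=-\rho+\mathcal N(w)$ with $\mathcal N(0)=0$. We claim that on the ball $\|w\|_*\le\delta$ the map $\mathcal N$ has Lipschitz constant $C(\eps+\delta)$ into the norm of the residual.

For the terms without $Z,Z'$ this follows from (\ref{adm}) and the identities
\begin{gather*}
\partial_s(aq)/a=\partial_sq+q\,\partial_sy,\qquad \nabla(aq)/a=\nabla q+(e^{\nabla y}-1)q_{n+1},\\
\nabla^-\bigl(a^2(e^{2p}-1)\bigr)/a^2=\nabla^-e^{2p}+(1-e^{-2\nabla^-y})(e^{2p_{n-1}}-1).
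\end{gather*}
The remaining terms are $Z/a$ and $Z'/a$, multiplied by fixed factors of norm at most $C\eps$. By Cauchy's estimates the first two derivatives of $K^j$ are $O(2^{-|j|})$. By shift covariance, $K^j$ is therefore bounded and Lipschitz in $\|\cdot\|_x$, with constant $C2^{-|j|}$. Also $\|a_{n+j}/a_n\|_x\le e^{\eps|j|}$. So an increment $\Delta w$ changes $Z/a$ and $Z'/a$ by at most $C(\|\nabla\Delta w\|_x+\|\Delta w\|_x/x)$.

This proves the claim. The contraction principle gives a solution with $\|w\|_*\le C\varrho$.
\end{Proof}

{\bf \thesection.4. Periodic waves.} On a constant background with $t=is/a$, the same substitution turns (\ref{sys}) into
\begin{equation}\label{cell}
\partial_sp=\nabla q,\qquad\partial_sq=-\tfrac12\nabla^-e^{2p}.
\end{equation}
For functions of period $k\ge3$ in $n$, with Fourier coefficients $\hat w_\nu(s)$, $-k/2<\nu\le k/2$, put
$$
\|w\|_\circ=\sum_\nu(1+|\nu|)^2\sup_{s\ge0}e^{s/k}|\hat w_\nu(s)| .
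$$

\begin{lemma}\label{wave}
Let $\delta_1,\delta_2,g'\in\mathbb R$ and $g\in\mathbb C$ be smaller in modulus than a suitable absolute constant. Then $(\ref{cell})$ has a $k$-periodic solution with zero means such that, at $s=0$,
\begin{equation}\label{bc}
\Im p=\delta_1\cos\tfrac{2\pi n}k,\qquad e^{\Re p}+\Re(gq)+g'|q|^2=\mathrm{const}+\delta_2\cos\tfrac{2\pi n}k .
\end{equation}
We have $\|(p,q)\|_\circ\le C(|\delta_1|+|\delta_2|)$, and the first two derivatives with respect to the parameters are bounded in this norm. At $s=0$ the following holds. If $\delta_1=0$, then $p=\delta_2\cos\frac{2\pi n}k+O(\delta_2^2+|g\delta_2|)$. If $\delta_2=0$, then the mean of $|q|^2$ is at least $\delta_1^2/4$.
\end{lemma}
\begin{Proof}
First prescribe $p(0)=\phi$, small and of zero mean. The nonlinear term of (\ref{cell}) is $-\nabla^-G$, where $G=(e^{2p}-1-2p)/2$. Its mean is zero. For $\nu\ne0$ its $\nu$th coefficient has modulus $\gamma_\nu|\hat G_\nu|$, where $\gamma_\nu=2|\sin(\pi\nu/k)|\ge4/k$, and the eigenvalues of $\mathcal A$ are $\pm\gamma_\nu$.

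Variation of constants bounds the decaying solution of the linear problem by $C(\|\phi\|+\|G\|_\circ)$, where $\|\phi\|=\sum(1+|\nu|)^2|\hat\phi_\nu|$. Both norms are algebra norms. By contraction we get a solution that is holomorphic in $\phi$, uniformly in $k$. The two components of a decaying eigenvector have equal moduli. Hence $q(0)=\mathcal H\phi+O(\|\phi\|^2)$, where $\mathcal H$ is a unimodular multiplier.

Modulo constants, (\ref{bc}) is an equation for $\phi$ whose real derivative is the identity when $\phi$ and the parameters vanish. The implicit function theorem gives all the assertions.
\end{Proof}

\section{A function of hyper-order two without a convergent subsequence}\label{example}

{\bf \thesection.1. Variation of the coefficients.} Fix small $\eta,\delta>0$, and then a large integer $j_0$. Put
$$
k_j=(j!)^{20},\qquad c_j=j^{-1/2}\log j,\qquad e_j=\sum\nolimits_{\nu\ge j}\nu^{-2}.
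$$
Let $\Theta$ be smooth and non-decreasing, with $\Theta=0$ on $(-\infty,1]$ and $\Theta=1$ on $[2,\infty)$. Given $J>j_0$, we construct solutions of (\ref{sys}) in stages $j=J,J-1,\dots,j_0$. The constants $C$ below do not depend on $J$ or $j_0$.

The solution of stage $j$ will be $(k_j,\eps_0/2+e_j)$-admissible. For some sequence $\alpha$ and an absolute constant $C_1$ it will also satisfy
\begin{equation}\label{ind}
t=is/\alpha\ \ (s\le k_j),\qquad |a(0)/\alpha-1|\le C_1\delta+e_j,\qquad |a(0)|,|b(0)|\le\tfrac52+e_j .
\end{equation}
Stage $J$ is the constant solution $a=\alpha=100c_J$, $b=0$, $t=is/a$.

Suppose that stage $j+1$ is done. Denote its values at $s=0$ by $a^0,b^0$, and put $k=k_j$, $k_+=k_{j+1}$, $\xi=\log|n|/\log k$. Define the following functions of $n$:
\begin{gather*}
\zeta=\Theta(|a^0|/c_j)\,(1-\Theta(|a^0|))\,(1-\Theta(|b^0|)),\qquad \kappa_j=\eta\,j^{-2+2\Theta(\xi-3)},\\
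\delta_1=\delta\,\zeta\,\Theta(\xi-2)(1-\Theta(\xi-5)),\qquad \delta_2=\zeta\,(1-\Theta(|n|/k_+))\log(c_j/c_{j+1}),\\
g=-4i\kappa_j\overline{b^0}a^0/|a^0|,\qquad g'=4\kappa_j|a^0| .
\end{gather*}
The supports of $\delta_1$ and $\delta_2$ are disjoint. The wave with $\delta_2$ raises $|a|$ near $n=0$, and the wave with $\delta_1$ spreads the values of $b$ far from $n=0$. By (\ref{adm}), the differences $\nabla$ of $\delta_1,\delta_2,g,g'$ are $O(1/k_+)$ in $\|\cdot\|_{k_+}$.

Let $(p,q)$ at the site $n$ be the wave of Lemma \ref{wave} with the parameters belonging to that site. Put $\chi(s)=1-\Theta(2s/(jk))$ and $\vartheta=\Theta(2|a^0|/c_j)$, so that $\vartheta=1$ wherever the wave is non-zero. Define
\begin{gather*}
\tilde y=y+\chi p,\qquad \tilde b=b-2ia^0\chi q,\\
1/\tilde\alpha=(1-\vartheta)/\alpha+\vartheta/a^0,\qquad\tilde t=t+is\chi\,(1/\tilde\alpha-1/\alpha).
\end{gather*}
Nothing changes for $s\ge jk$, so there (\ref{adm}) persists and the residual is zero.

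Let $s\le jk$. From (\ref{adm}) at the height $k_+$ we get $\|\nabla(1/\alpha)/a^0\|_{k_+}\le C/k_+$. Moreover, $|a^0|^{-2}\le4j$ on the support of $\vartheta$. Therefore
\begin{gather*}
\|\tilde\tau/a^0\|_{jk}\le Cj^2k/k_+,\qquad \|a/a^0-1\|_{jk}\le Cjk/k_+,\\
\tilde\theta a^0-i=i(a^0/\alpha-1)\bigl(1-\vartheta\,(s\chi)'\bigr).
\end{gather*}
Together with (\ref{ind}) and Lemma \ref{wave}, this bounds the left side of (\ref{adm}) for the new triple by $C(\delta+e_j)\le\eps_0/2$. Also $|\tilde a|,|\tilde b|\le3$ there.

We estimate the residual for $s\le jk$ in the norm $\|\cdot\|_k$. The terms in which a derivative or difference falls on $y$, $b$, $a^0$ or a parameter are $O(1/k_+)$. The terms with $Z,Z'$ are $O(j^2/k_+)$. For $s\le jk/2$ we have $\tilde\theta=i/a^0$ wherever the wave is non-zero, so the other terms cancel by (\ref{cell}) up to $O(j/k_+)$. For $s\ge jk/2$ they are $O(e^{-j/2}/k)$. Hence
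$$
\varrho\le Cj^{5/2}\bigl(j^2k/k_++e^{-j/2}\bigr)\le j^{-10}.
$$
Lemma \ref{corr} now gives the solution of stage $j$. At $s=0$ it satisfies
\begin{equation}\label{step}
a=a^0e^{p+O(j^{-10})},\qquad b=b^0-2ia^0\bigl(q+O(j^{-10})\bigr).
\end{equation}
Property (\ref{ind}) holds with $\tilde\alpha$. Indeed, $a^0/\tilde\alpha-1=(1-\vartheta)(a^0/\alpha-1)$, and the wave vanishes where $\vartheta\ne1$, $|a^0|\ge2$ or $|b^0|\ge2$.

\medskip

{\bf \thesection.2. Estimates of the coefficients.} In the next lemma all values are taken at $s=0$.

\begin{lemma}\label{bdry}
After stage $j$ we have $|a_0|\ge c_j$, and $|a_n|+|b_n|\le Cc_j$ for $|n|\le k_j^3$.

There is $n_0$, independent of $J$, such that after the last stage, for $n_0\le n\le k_J$ and $n-\log^3n\le m\le n$,
\begin{equation}\label{big}
\max\{|a_n|,|b_n|\}\ge\frac\eta3,\qquad |a_n|\ge\frac1n,\qquad |a_m-a_n|+|b_m-b_n|\le\frac{|a_n|}{10}.
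\end{equation}
\end{lemma}
\begin{Proof}
If $|n|\le k_j^3$, then $\delta_1=0$ at all stages $\nu\ge j$. By (\ref{step}) and Lemma \ref{wave}, stage $\nu$ changes $b_n$ by $O(|a_n|/\nu)$, and it changes $\log|a_n|$ by
$$
\delta_2\cos(2\pi n/k_\nu)+O(\nu^{-2}+|b_n|/\nu).
$$
Let $j_*$ be the least index $\ge j$ with $k_{j_*}\ge|n|$, or $J$ if there is none. The cosine is $1+O(\nu^{-40})$ for $\nu>j_*$, and $\delta_2=0$ for $j\le\nu\le j_*-3$. Since $\sum_{\nu\ge j}c_\nu/\nu\le Cc_j$, descending induction gives
$$
99c_{j_*}\le|a_n|\le101c_{j_*},\qquad|b_n|\le Cc_j .
$$
In this induction $\zeta=1$ whenever $|n|\le2k_{\nu+1}$. The first assertion follows.

Now fix a large $n$, and let $j_*$ be the least index with $k_{j_*}\ge n$. Consider the stages with $3<\xi\le7$. For them $j\ge j_*/8$, so $c_j\le3c_{j_*}$, and $\delta_2=0$. The parameters $g,g'$ were chosen so that, by (\ref{bc}), the quantity
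$$
|a^0|e^{\Re p}+\kappa_j|b^0-2ia^0q|^2
$$
is constant along the wave with frozen parameters. It therefore equals its mean. The means of $p$ and $q$ vanish, so Jensen's inequality, Lemma \ref{wave} and (\ref{step}) give, \textit{at every site},
\begin{equation}\label{gain}
|a|+\kappa_j|b|^2\ge|a^0|+\kappa_j|b^0|^2+\kappa_j|a^0|^2\delta_1^2-Cj^{-10}.
\end{equation}

Let $I_j=|a|+\kappa_j(|b|^2-1)$ after stage $j$. Just before these stages $I\ge98c_{j_*}$. By (\ref{gain}),
$$
I_j\ge I_{j+1}-(\kappa_j-\kappa_{j+1})(1-|b^0|^2)+\kappa_j|a^0|^2\delta_1^2-Cj^{-10},
$$
where $0\le\kappa_j-\kappa_{j+1}\le C\kappa_j(\log j)/j$. We claim that $I_j\ge\min\{I_{j+1}-Cj^{-2},1/2\}$ as long as $I_{j+1}\ge90c_{j_*}$.

This is clear if $|b^0|\ge1$ or $|a^0|\ge1$. It is also clear if $\xi\le4$, when $\kappa_j\le j^{-2}$, and if $\xi\ge6$, when $\kappa_j=\kappa_{j+1}$. In the remaining case $|a^0|\ge I_{j+1}\ge2c_j$, so $\delta_1=\delta$. The gain is then at least $\kappa_j\delta^2(\log j)^2/j$, which exceeds $\kappa_j-\kappa_{j+1}$.

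The errors $Cj^{-2}$ add up to $o(c_{j_*})$. Hence $I\ge90c_{j_*}$ throughout, and at the end $|a|+\eta|b|^2\ge\eta$. Also $|a|\ge c_{j_*}/2$, because the wave vanishes when $|a^0|\le c_j$.

At the first stage with $k_j^8\le n$, inequality (\ref{adm}) shows that $a$ and $b$ vary by $o(|a_n|)$ on $[n-\log^3n,n]$. Later waves vanish on this interval. By (\ref{step}), the corrections alone change $a$ and $b$ by $O(j_0^{-9}|a_n|)$ in total. This proves (\ref{big}).
\end{Proof}

{\bf \thesection.3. Meromorphic continuation and growth.} For a state $(b,m,l)$ put $W=\la-b-l$ and
$$
\Psi=(\Psi_1,\Psi_2,\Psi_3)=\frac{(1,\ W+m,\ Wm)}{W-m}.
$$
By (\ref{ric}), both $m$ and $W$ solve $\dot X=(\la-b-X)X-A$, where $A=m^{(1)}$. Hence $\Psi$ satisfies the linear system
\begin{equation}\label{lin}
\dot\Psi_1=(b-\la)\Psi_1+\Psi_2,\qquad\dot\Psi_2=2\Psi_3-2A\Psi_1,\qquad\dot\Psi_3=(\la-b)\Psi_3-A\Psi_2 .
\end{equation}

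\begin{lemma}\label{growth}
Let $\Psi=\sum\Psi^{(\nu)}\la^{-\nu}$ correspond to the state $\Pi_0(0)$ of the last stage. Then $\|\Psi^{(\nu)}\|\le(Cc_j)^\nu$ for $k_j^2\le\nu\le k_{j+1}^2$ and $j_0\le j<J$.
\end{lemma}
\begin{Proof}
At the height $s=k_j$, the stages after $j$ act only through their corrections. So Lemma \ref{bdry} and (\ref{adm}) give $|a_0|\ge c_j/2$ and $|a_n|+|b_n|\le Cc_j$ for $|n|\le k_j^3$ at this height. By (\ref{adm}) again, $|a_0(s)|\ge(c_j/2)(2k_j)^{-\eps_0}$ for $s\le k_j$. Hence $\int_0^{k_j}|\theta_0|\,ds\le k_j^2$.

By (\ref{lift}) and (\ref{lin}), $\Psi=G\,\Psi(\Pi_0(k_j))$, where $G$ is an entire matrix function of $\la$ with $\|G\|\le e^{Ck_j^2}$ for $|\la|\le100$.

At the height $k_j$ replace $b_n,A_n$ by zero for $|n|>k_j^3$. By Lemma \ref{chain} this changes $\Pi_0$ by $O(2^{-k_j^3})$. Apply the same lemma to the truncated data after dividing $\la,b,a,m,l$ by $Cc_j$ and multiplying $\tau$ by $Cc_j$. By uniqueness, the new state extends to $|\la|\ge Cc_j$, and its vector $\Psi$ is $O(1/c_j)$ there. Cauchy's formula gives
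$$
\|\Psi^{(\nu)}\|\le e^{Ck_j^2}\bigl((Cc_j)^\nu+100^\nu2^{-k_j^3}\bigr),
$$
which proves the lemma.
\end{Proof}

Let $J\to\infty$ along a sequence on which all $a_n(0),b_n(0)$ converge. From now on $a_n,b_n$ denote the limits. They are bounded by $3$ and satisfy (\ref{big}) for all $n\ge n_0$. They also satisfy $a_n\ne0$, since $|a_0|\ge c_{j_0}$ and $|\nabla y|\le1$.

At $s=0$ we have $\tau=0$, so $m_0$ and $l_0$ are ordinary continued fractions. Each $\Psi^{(\nu)}$ is a polynomial in finitely many $a_n,b_n$. Thus Lemma \ref{growth} holds in the limit for all $j\ge j_0$, and
$$
\|\Psi^{(\nu)}\|^{1/\nu}=O\bigl((\log\log\nu)^{3/2}(\log\nu)^{-1/2}\bigr).
$$
So $\Psi(1/z)$ is entire, and $\log\log\max_{|z|=r}\|\Psi(1/z)\|=O(r^2\log^3r)$. The fraction (\ref{CF}) equals
$$
F=m_0/a_0^2=(\Psi_2-1)/(2a_0^2\Psi_1).
$$
Hence $F(1/z)$ is meromorphic in $\mathbb C$, with $\log T(r)=O(r^2\log^3r)$.

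Moreover, $\Psi_1^{(1)}=1$ and $|\Psi_1^{(\nu)}|\le(Cc_{j_0})^{\nu-1}$ for all $\nu\ge1$. For $\nu<k_{j_0}^2$ this follows from Lemma \ref{bdry}, since $\Psi_1^{(\nu)}$ is the $(0,0)$ entry of the $(\nu-1)$th power of the Jacobi matrix. So $\Psi_1$ has no finite zeros, and $F$ has no poles, for $|\la|\ge Cc_{j_0}$.

\medskip

{\bf \thesection.4. Poles of the approximants.} Let $p_n$ be the monic denominators of (\ref{CF}). For $\mu\in[200,300]$ put $F_\mu=(\la-\mu)F-1$. Since $p_n(\mu)\ne0$ for all $n$, Christoffel's formula shows that no Hankel determinant of $F_\mu$ vanishes. It also shows that the poles of its approximant $R_{n-1}$ are the zeros of
$$
\bigl(p_n(\la)p_{n-1}(\mu)-p_{n-1}(\la)p_n(\mu)\bigr)/(\la-\mu).
$$

\begin{lemma}\label{poles}
There is $r_*>0$, depending only on $\eta$, such that for almost every $\mu\in[200,300]$ all but finitely many approximants of $F_\mu$ have a pole in $|\la|>r_*$.
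\end{lemma}
\begin{Proof}
Let $E_n$ be the set of $\mu$ for which $R_{n-1}$ has no such pole. By the Borel--Cantelli lemma it suffices to show that, for large $n$, the set $E_n$ has no three points $\mu_1,\mu_2,\mu_3$ at mutual distances at least $n^{-2}$. Suppose that it has.

Write $w=p_n/p_{n-1}=\la-b_n-l(\la)$, where $l=a_{n-1}^2/(\la-b_{n-1}-\cdots)$ is a finite continued fraction. Then $|l|\le1$ for $|\la|\ge20$, so the values $w_i=w(\mu_i)$ are at least $n^{-2}/2$ apart. The function $w$ omits them in the annulus $r_*<|\la|<150$. Hence
$$
\frac{(w-w_2)(w_3-w_1)}{(w-w_1)(w_3-w_2)}
$$
omits $0,1,\infty$ there, and it is $O(n^2)$ on $|\la|=100$. By Schottky's theorem it is at most $n^{C'}$ on $|\la|=2r_*$, where $C'$ denotes constants depending on $r_*$. Therefore the function
$$
\phi=\frac{\la-\mu_1}{w-w_1}=\Bigl(1-\frac{l(\la)-l(\mu_1)}{\la-\mu_1}\Bigr)^{-1},
$$
which is analytic for $r_*<|\la|\le\infty$, satisfies $|\phi|\le n^{C'}$ for $|\la|\ge2r_*$. Put $m=\lfloor\log^2n\rfloor$, $a=a_n$ and $b=b_n$.

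Suppose first that $|a|\ge|b|/100$, so that $|a|\ge\eta/300$. Let $\pi^*/\pi$ be the $m$th convergent of $1/w$, with $\pi$ monic. Since $1/w=\phi/(\la-\mu_1+w_1\phi)$,
$$
\pi\phi-\pi^*(\la-\mu_1+w_1\phi)=a_{n-1}^2\cdots a_{n-m}^2\,\la^{-m}+\cdots .
$$
In the unit disc $|\pi|,|\pi^*|\le C^m$, with an absolute constant $C$. Cauchy's inequality on $|\la|=2r_*$ and (\ref{big}) give $(\eta/400)^{2m}\le n^{C'}(Cr_*)^m$. This is false for small $r_*$ and large $n$.

Now suppose that $|a|<|b|/100$, so that $|b|\ge\eta/3$. Let $\tilde l$ consist of the first $D=\lfloor\log^3n\rfloor$ terms of $l$, and define $\tilde\phi$ from $\tilde l$ by the second formula for $\phi$. By (\ref{big}), $|\tilde l|\le|a|$ for $|\la-b|\ge|b|/20$. So $\tilde\phi$ is analytic and bounded by $2$ there. On $|\la|=100$ we have $|\phi-\tilde\phi|\le C2^{-D}$.

Let $P$ be $(\la/b)^m$ times the Taylor polynomial of degree $m$ of $(b/\la)^m$ at $b$. The coefficients of that polynomial in powers of $\la/b-1$ have moduli adding up to at most $4^m$. Also $P-1$ vanishes to order $m+1$ at $b$. Hence $|P-1|\le2^{-m}$ on $|\la-b|=|b|/20$. For small $r_*$ we also have $|P|\le2^{-m}$ on $|\la|=2r_*$. Moving the contour $|\la|=100$ to these two circles, we obtain
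$$
\frac1{2\pi i}\oint\tilde\phi P\,d\la=-\tilde l(\mu_1)+O(2^{-m}),\qquad\frac1{2\pi i}\oint\phi P\,d\la=O(n^{C'}2^{-m}).
$$
The two integrals differ by at most $e^{O(m)}2^{-D}$. But $|\tilde l(\mu_1)|\ge|a|^2/1000\ge n^{-3}$, a contradiction.
\end{Proof}

{\bf \thesection.5. Proof of Theorem \ref{main}$(b)$.} The number $r_*$ does not depend on $j_0$. So we can take $j_0$ large enough for $F$ to be analytic in $|\la|\ge r_*$. Choose $\mu$ by Lemma \ref{poles} and put
$$
f(z)=\la F_\mu(\la),\qquad\la=r_*/z .
$$
Then $f$ is meromorphic in $\mathbb C$ and analytic for $|z|\le1$, and $\log T(r,f)=O(r^2\log^3r)$. Its interpolants $H_n(z)=\la R_n(\la)$ have poles in $|z|<1$ for all large $n$. \hfill$\scriptstyle\blacksquare$

\begin{remark}
By Theorem \ref{main}$(a)$, both the hyper-order and the lower hyper-order of this function equal $2$. The exponent has the same origin in both parts. About $\log n$ scales lie below $n$, and each of them contributes a square: an exceptional area in Lemma \ref{quasi}, and a variance in (\ref{gain}).
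\end{remark}

\begin{remark}
We have not determined whether the factor $\log^3r$ can be removed, or whether a function of this growth in Theorem \ref{main}$(b)$ can be entire. We also do not prove that the exponent $2$ is optimal for the basis functions of Theorem \ref{other}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BGW} G. A. Baker, J. L. Gammel, J. G. Wills, An investigation of the applicability of the Pad\'e approximant method, J. Math. Anal. Appl. 2 (1961), 405--418.
\bibitem{Bus} V. I. Buslaev, On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants, Sb. Math. 193 (2002), 811--823.
\bibitem{Chu} P. Chunaev, Interpolation by generalized exponential sums with equal weights, arXiv:1906.01332.
\bibitem{CD} P. Chunaev, V. Danchenko, Approximation by amplitude and frequency operators, J. Approx. Theory 207 (2016), 1--31; arXiv:1409.4188.
\bibitem{Gas} M. G. Gasymov, Spectral analysis of a class of second-order non-self-adjoint differential operators, Funct. Anal. Appl. 14 (1980), 11--15.
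\bibitem{GH} \'E. Ghys, P. de la Harpe (eds.), Sur les groupes hyperboliques d'apr\`es Mikhael Gromov, Birkh\"auser, 1990.
\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001), 155--203.
\bibitem{Kam} D. W. Kammler, Prony's method for completely monotonic functions, J. Math. Anal. Appl. 57 (1977), 560--570.
\bibitem{Lub85} D. S. Lubinsky, Pad\'e tables of a class of entire functions, Proc. Amer. Math. Soc. 94 (1985), 399--405.
\bibitem{Lub95} D. S. Lubinsky, Convergence of diagonal Pad\'e approximants for functions analytic near $0$, Trans. Amer. Math. Soc. 347 (1995), 3149--3157.
\bibitem{Lub03} D. S. Lubinsky, Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture, Ann. of Math. 157 (2003), 847--889.
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.
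\bibitem{Pom} Ch. Pommerenke, Pad\'e approximants and convergence in capacity, J. Math. Anal. Appl. 41 (1973), 775--780.
\bibitem{SL} A. Sidi, D. S. Lubinsky, Convergence of exponential interpolation for completely bounded functions, J. Approx. Theory 39 (1983), 185--190.
\bibitem{Tes} G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.
\bibitem{Wal} H. Wallin, The convergence of Pad\'e approximants and the size of the power series coefficients, Applicable Anal. 4 (1974), 235--251.
\end{thebibliography}

\end{document}
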